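# Subquadratic Krylov Subspace Methods for Multilevel Toeplitz Systems and Multivariate Interpolation

Claude

*Autonomous unpublished manuscript*

## Abstract

Multilevel Toeplitz matrices describe many linear problems on multivariate polynomials and stationary lattice models. However, for systems of order $N$ with five or more levels, no known exact solver improves on the quadratic cost of Wiedemann's method by a power of $N$. The same holds for interpolation at $N$ arbitrary points in five or more variables. We show that both problems can be solved in truly subquadratic time for every fixed dimension $d$ and over every field. For $d\ge4$, our randomized algorithm uses $O(N^{2-\delta_d+\epsilon})$ field operations, where $\delta_d=4/(5(d-1)^2+4)$. It needs no genericity assumption, handles singular and rectangular systems, and also computes the rank.

## 1 Introduction

A $d$-level Toeplitz matrix has rows and columns indexed by points of $\mathbb Z^d$, and its entries depend only on the difference of the indices. Such matrices arise in multivariate interpolation, in polynomial system solving, and as covariance matrices of stationary random fields. For $d=1$, systems of order $N$ can be solved in nearly linear time (Brent et al., 1980). Khalil et al. (2013) describe the extension to several levels as a main challenge for structured linear algebra.

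Two general approaches are available. First, matrix-vector products take nearly linear time, so the Krylov method of Wiedemann (1986) has nearly quadratic cost (see Mourrain and Pan, 2000). Second, a system on a cube has displacement rank $O(N^{1-1/d})$. The solvers of Bostan et al. (2008) and Khichane and Neiger (2026) therefore have exponent $1+(\omega-1)(1-1/d)$, where $\omega$ is the exponent of matrix multiplication. Even the recent bound $\omega\le9/4$ (OpenAI, 2026; Amanov et al., 2026) makes this smaller than two only for $d\le4$.

For interpolation, nearly linear algorithms exist for structured nodes (van der Hoeven and Schost, 2013) and, after a precomputation, for generic nodes in the plane (Neiger et al., 2020). For arbitrary nodes, Mohapatra (2026) has recently obtained a near-quadratic algorithm over finite fields. As far as we know, it has remained open whether either problem admits an exponent below two in every fixed dimension.

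We answer this question affirmatively. Our contributions are: (i) a preconditioner, built from translates of a few precomputed vectors, that reduces a Toeplitz system to a thin boundary region; (ii) a construction of this preconditioner that works for worst-case inputs; (iii) a complexity analysis giving the exponent $2-4/(5(d-1)^2+4)$ for solving, rank and kernel computation when $d\ge4$; and (iv) the same bound for interpolation at arbitrary nodes and for Macaulay systems. The explicit exponent uses the 2026 bounds for matrix multiplication. An exponent below two already follows from a result of Lotti and Romani (1983).

## 2 Preliminaries on Multilevel Toeplitz Systems

### 2.1 Notation and problem setup

Let $\mathbb F$ be a field, and let $d\ge2$ and $p,q\ge1$ be fixed. We consider a box
$$\mathcal B=\prod_{i=1}^d\{0,\dots,n_i-1\},\qquad N=n_1\cdots n_d,$$
whose longest side is $n_1$. A set $\Omega\subseteq\mathcal B$ is *order-convex* if $\alpha\le\alpha'\le\alpha''$ componentwise and $\alpha,\alpha''\in\Omega$ imply $\alpha'\in\Omega$. Examples are boxes and the exponent sets of polynomials of bounded total degree.

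Let $\mathcal L=\mathbb F[x_1^{\pm1},\dots,x_d^{\pm1}]$. We identify $\mathcal L^{q+p}$ with the finitely supported functions on the set of *positions* $\mathbb Z^d\times\{1,\dots,q+p\}$. The first $q$ copies of $\mathbb Z^d$ are the *input sheets*, and the other $p$ are the *output sheets*. We write $\mathbf 1_y$ for the indicator of a position $y$, so that $x^w\mathbf 1_y=\mathbf 1_{y+w}$.

Let $J$ be a set of input positions and $I$ a set of output positions, each meeting every sheet in an order-convex subset of $\mathcal B$. A matrix $A\in\mathcal L^{p\times q}$ with exponents in $\mathcal B-\mathcal B$ defines the *$d$-level Toeplitz matrix*
$$T:\mathbb F^J\to\mathbb F^I,\qquad Tu=(Au)|_I.\tag{1}$$
It is given by $O(N)$ field elements. The usual definition is the case $p=q=1$ with both index sets equal to $\mathcal B$. Hankel matrices are obtained by reflecting $J$.

In the spirit of Khalil et al. (2013), we work with a module of polynomials. Put
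$$\mathcal M=\{(u,Au):u\in\mathcal L^q\},\qquad C=I\cup\{\text{input positions outside }J\}.$$
Solving $Tu=\varphi$ means finding an element of $\mathcal M$ that agrees on $C$ with $\varphi$, extended by zero. The module $\mathcal M$ is invariant under translations, and only the constraint set $C$ is not.

### 2.2 Cost model

We count field operations. The notation $O^*(\cdot)$ hides a factor $N^\epsilon$ for an arbitrary fixed $\epsilon>0$. Constants may depend on $d,p,q,\epsilon$ and the matrix multiplication algorithm used over $\mathbb F$.

Random elements are drawn independently and uniformly from a finite set $\Sigma\subseteq\mathbb F$. *With high probability* means with failure probability at most $N^{O(1)}/|\Sigma|$, and we take $|\Sigma|$ to be at least a sufficiently large power of $N$. By the Schwartz–Zippel lemma, a nonzero polynomial of degree $N^{O(1)}$ is nonzero at a random point with high probability.

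If $\mathbb F$ is too small, we use an extension of degree $O(\log N)$. This changes neither ranks nor solvability. Solutions and nonzero kernel vectors over $\mathbb F$ are recovered by taking coordinates in an $\mathbb F$-basis that contains $1$.

Let $\mathrm{MM}(a,b,c)\ge ab+bc+ca$ denote the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. Let $\omega(s,s,t)$ be the exponent of $\mathrm{MM}(N^s,N^s,N^t)$. For $0<s\le t$, define the excess over the input size as
$$\gamma(s,t)=\omega(s,s,t)-s-t\le s.$$
Lotti and Romani (1983) show that $\omega(1,1,k)-k\to1$ as $k\to\infty$. By homogeneity,
$$\gamma(s,t)/s\to0\quad\text{as }s\to0\text{ with }t\text{ fixed}.\tag{2}$$
Theorem 1.2 of Amanov et al. (2026), which builds on OpenAI (2026) and Uznański (2026), gives over every field
$$\omega\le\frac94,\qquad \gamma(s,t)\le\frac{s^2}{4t}.\tag{3}$$

## 3 Krylov Subspace Methods for Multilevel Toeplitz Systems

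The method has two integer parameters: a resolution $R$ and a block size $b$, with $R^d\le b\le N/R$. We impose the constraints in at most $R$ stages, followed by one boundary correction. Each stage solves a system with $O(N/R)$ equations.

The stages together still use $O(N)$ Krylov vectors, but each vector has length only $O(N/R)$. Computing such a vector involves dense matrices of order up to $R^{d-1}$, which would cancel the gain if the vectors were processed one at a time. We therefore process them in blocks of size $b$. For suitable parameters, (2) then makes the overhead smaller than $R$ by a power of $N$.

Proofs for this section are given in Appendix A.

### 3.1 Basic operations

The first lemma is a variant of the Toeplitz preconditioning of Kaltofen and Saunders (1991). It holds for all $d\ge1$.

**Lemma 3.1.** *Let $Y$ be a finite set of positions, let $K\in\mathbb F^{c\times Y}$ have rank $c$, and let $Z\subset\mathbb Z^d$ have $c$ elements. If $P=(\pi_{y-j})_{y\in Y,j\in Z}$ with independent indeterminates $\pi$, then $\det(KP)\ne0$.*

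For linear solves, we use the block Wiedemann method (Coppersmith, 1994) with the sparse projections of Eberly et al. (2007). Casacuberta and Kyng (2022) have combined these projections with rectangular matrix multiplication to invert sparse matrices.

**Lemma 3.2.** *Let $B\in\mathbb F^{m\times m'}$ have rank $m$, where $m'=O(N)$. Suppose that $B$ can be applied to $b$ vectors at cost $\sigma\ge bm'$. With high probability, one can select a right inverse $B^+$ and apply it to $O(b)$ given vectors at cost*
$$O^*\big((1+m/b)(\sigma+b^\omega)\big).$$
*Neither $B^+$ nor the event of success depends on these vectors.*

Next, we divide each sheet into cells. Let
$$w_i=\lceil n_i/R\rceil,\qquad m_i=\lceil n_i/w_i\rceil,\qquad v=\prod_{i=1}^dw_i,\qquad \rho=\prod_{i=2}^dm_i.$$
Set $e_i=1$ if $n_i\ge R$ and $e_i=0$ otherwise. Then $e_1=1$. We have $R/2\le m_i\le R$ if $e_i=1$, and $w_i=1$ if $e_i=0$. Moreover,
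$$\rho\le R^{d-1},\qquad v\rho=\Theta(N/R).$$

The *cell* with index $z\in\mathbb Z^d$ in a given sheet is $Q=\prod_i[z_iw_i,(z_i+1)w_i)$, where all intervals consist of integers. Let
$$W=\prod_i[-e_iw_i,e_iw_i],\qquad Q^+=Q+W.$$
The set $Q^+$ is a union of at most $3^d$ cells, called the *neighbors* of $Q$. We regard $\mathbb F^W$ as a space of Laurent polynomials.

For a set of positions $Y$, let $Y^\circ$ be the union of the cells $Q$ with $Q^+\subseteq Y$. For any function $g$ on the positions,
$$g|_Y=0\ \text{ and }\ h\in\mathbb F^W\quad\Longrightarrow\quad(hg)|_{Y^\circ}=0.\tag{4}$$

**Lemma 3.3.** *Let $g_1,\dots,g_k$ be stored elements of $\mathcal M$ with $k=O(\rho)$, and let $Y$ be contained in $O(\rho)$ cells. The map*
$$(\mathbb F^W)^k\to\mathbb F^Y,\qquad(h_1,\dots,h_k)\mapsto\Big(\sum_ih_ig_i\Big)\Big|_Y\tag{5}$$
*can be applied to $a=O(N)$ inputs at cost $O^*(\tau(a))$, where*
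$$\tau(a)=NR^{-d}\,\mathrm{MM}(R^{d-1},R^{d-1},a).$$

### 3.2 Construction of the preconditioner

For the rest of Section 3, we assume that $T$ is surjective. This assumption is removed in Section 4.

Let $D=C^\circ$. For $t=0,\dots,m_1$, obtain $D_t$ from $D$ by deleting the output cells with $z_1\ge t$. Thus $D_0$ consists of input cells, and $D_{m_1}=D$. Define
$$S_t=\{g\in\mathcal M:g|_{D_t}=0\},\qquad \Lambda_t=D_{t+1}\setminus D_t^\circ\quad(t<m_1),\qquad \Lambda=C\setminus D^\circ.$$
The layer $\Lambda_t$ contains the new constraints of stage $t$, together with those old constraints that a translation may destroy. Let $k_t$ be its number of cells.

**Lemma 3.4.** *Each of the sets $\Lambda_t$ and $\Lambda$ is contained in $O(\rho)$ cells. For every $t<m_1$, there are $g_1,\dots,g_{k_t}\in S_t$ for which the map (5) with $Y=\Lambda_t$ is surjective.*

Imposing constraints in stages is familiar from univariate Padé approximation (Beckermann and Labahn, 1994), where one maintains a basis of a solution module. In several variables, such a module may need many generators. Lemma 3.4 shows that a few *random* elements of $S_t$ suffice for the next stage.

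Algorithm 1 draws the elements for all stages in advance, carries them along, and uses each of them as a generator only once. Sampling from $S_0$ is immediate: choose $u$ at random on the $O(N)$ input positions outside $D$, and compute $Au$.

**Algorithm 1: Approximate fundamental solutions**

1. For each output cell $Q\subseteq D$, fix $y_Q\in Q$. Create the vector $\Gamma_Q=0$ with *target* $\mathbf 1_{y_Q}$.
2. For each $t<m_1$, draw a group of $k_t$ independent random elements of $S_0$, each with target $0$.
3. For $t=0,\dots,m_1-1$:
   - Remove group $t$, and let $g_1,\dots,g_{k_t}$ be its current members. Let $B_t$ be the map (5) with $Y=\Lambda_t$.
   - Select $B_t^+$ by Lemma 3.2.
   - For every remaining vector $f$, including each $\Gamma_Q$, let $\psi$ be its target. Compute $h=B_t^+\big((f-\psi)|_{\Lambda_t}\big)$ and replace $f$ by $f-\sum_ih_ig_i$.
4. Return the vectors $\Gamma_Q$.

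**Proposition 3.5.** *With high probability, Algorithm 1 returns vectors $\Gamma_Q\in\mathcal M$ that agree with $\mathbf 1_{y_Q}$ on $D$.*

Let $I'$ be the set of output positions in $D^\circ$. The preconditioner is the linear map $E:\mathbb F^{I'}\to\mathcal M$ given by
$$E\mathbf 1_y=x^{y-y_Q}\,\Gamma_Q\qquad(y\in Q\subseteq I').$$
Applying (4) to $\Gamma_Q-\mathbf 1_{y_Q}$ shows that
$$E\varphi\text{ agrees on }D^\circ\text{ with }\varphi\text{ extended by zero.}\tag{6}$$

### 3.3 The boundary system

By (6), only the $O(N/R)$ constraints in $\Lambda$ remain. We treat them as a separate system, as in capacitance matrix methods (Buzbee et al., 1971).

Let $J'$ be the set of the $O(N)$ input positions outside $D^\circ$. For $u\in\mathbb F^{J'}$, put
$$\Phi u=(u,Au)-E\big((Au)|_{I'}\big),\qquad B_\partial u=(\Phi u)|_\Lambda.$$

**Algorithm 2: Solving $Tu=\varphi$ for surjective $T$**

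1. Run Algorithm 1 and compute $f=E(\varphi|_{I'})$.
2. Extend $\varphi$ by zero and compute $u'=B_\partial^+\big((\varphi-f)|_\Lambda\big)$ by Lemma 3.2.
3. Return the input part of $f+\Phi u'$.

**Proposition 3.6.** *With high probability, Algorithm 2 returns $T^+\varphi$, where $T^+$ is a right inverse of $T$ that does not depend on $\varphi$.*

## 4 Complexity analysis

We first bound the cost in terms of $R$ and $b$, and then choose these parameters. To *solve* a linear system will mean three things: computing its rank, finding a solution or reporting that there is none, and finding a nonzero kernel vector if one exists. Both theorems are proved in Appendix B.

**Theorem 4.1.** *Let $T$ be any matrix of the form (1), of arbitrary rank, and let $R^d\le b\le N/R$. With high probability, the system $Tu=\varphi$ can be solved at cost*
$$O^*\Big(\frac Nb\,\tau(b)+Nb^{\omega-1}+R^2\tau(R^d)\Big).\tag{7}$$

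The three terms account for the Krylov sequences, the block Hankel systems in Lemma 3.2, and the updates of the carried vectors.

**Theorem 4.2.** *For every field and every fixed $d$, there is a $\delta>0$ such that all systems of the form (1) can be solved, with high probability, in $O(N^{2-\delta})$ operations. For $d\ge4$, the cost is*
$$O^*(N^{2-\delta_d}),\qquad \delta_d=\frac{4}{5(d-1)^2+4}.$$

The first statement uses only (2), and the second uses (3). Table 1 compares the resulting exponents with the earlier ones.

| $d$ | 4 | 5 | 6 | 10 |
|---|---|---|---|---|
| Wiedemann's method | 2 | 2 | 2 | 2 |
| Displacement rank | 1.938 | 2 | 2.042 | 2.125 |
| Theorem 4.2 | 1.919 | 1.953 | 1.969 | 1.991 |

*Table 1: Exponents for systems on a cube, using (3) and rounded up.*

## 5 Applications

We now turn to interpolation. The associated Vandermonde matrix is not Toeplitz, but its randomly weighted normal equations are of Hankel type. Proofs are given in Appendix C.

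**Corollary 5.1.** *Let $d\ge4$, and let $\Omega\subseteq\mathcal B$ be order-convex. Let $a_1,\dots,a_m\in\mathbb F^d$ and $\varphi_1,\dots,\varphi_m\in\mathbb F$ be arbitrary, with $m=O(N)$. With high probability, the interpolation system*
$$\sum_{\alpha\in\Omega}f_\alpha a_k^\alpha=\varphi_k,\qquad k=1,\dots,m,$$
*can be solved in $O^*(N^{2-\delta_d})$ operations.*

This covers bounds on the individual degrees and on the total degree. In both cases, $N$ is within a constant factor of the number of unknown coefficients. The kernel part of the statement finds a hypersurface of a prescribed maximal degree through the given points whenever one exists.

The second application concerns Macaulay matrices and includes Nullstellensatz certificates of a prescribed degree.

**Corollary 5.2.** *Let $d\ge4$ and $q$ be fixed. Let $g,f_1,\dots,f_q$ be polynomials in $d$ variables of total degree at most $k$, and put $M=\binom{k+d}{d}$. With high probability, $O(M^{2-\delta_d+\epsilon})$ operations suffice to find a representation $g=\sum_iu_if_i$ with $\deg(u_if_i)\le k$, or to report that there is none. The dimension of the space of all such sums is obtained at the same cost.*

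## 6 Conclusion

We have shown that multilevel Toeplitz systems and interpolation at arbitrary nodes can be solved in truly subquadratic time in every fixed dimension and over every field.

The result has several limitations. It does not give nearly linear time, and it does not improve the known exponents for $d\le3$. The algorithm is of Monte Carlo type, although any returned solution can be checked within the same cost. It assumes exact arithmetic, its constants grow at least exponentially with $d$, and it relies on fast rectangular matrix multiplication, so we make no claim about stability or practical speed. It remains open whether the saving in the exponent can be raised from order $1/d^2$ to order $1/d$.

## Appendix

### A Proofs of results in Section 3

**Proof of Lemma 3.1.** Order $\mathbb Z^d$ lexicographically. Order the positions first by sheet and then lexicographically. Both orders are invariant under translation.

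After invertible row operations, the largest positions in the supports of the rows of $K$ are $y_1>\dots>y_c$. List $Z$ as $j_1<\dots<j_c$. Entry $(k,l)$ of $KP$ is a linear form whose variable of largest index is $\pi_{y_k-j_l}$. Hence $\pi_{y_1-j_1}$ occurs only in entry $(1,1)$. Its coefficient in $\det(KP)$ is a nonzero scalar times the complementary minor, which is nonzero by induction on $c$. ∎

**Proof of Lemma 3.2.** We use two results of Eberly et al. (2007).

(a) Let $G$ have order $\ell b$, with nonzero leading minors of orders $b,2b,\dots,\ell b$. Let $U$ be the vertical stack of $\ell$ identity matrices of order $b$. Let $\Delta$ be diagonal, with $\ell$ indeterminates each repeated $b$ times consecutively, and put $\tilde G=\Delta G\Delta$. Then
$$K_r=[U,\tilde GU,\dots,\tilde G^{\ell-1}U],\qquad K_l=[U,\tilde G^TU,\dots,(\tilde G^T)^{\ell-1}U]^T$$
have nonzero determinants (their Theorem 2.1 and Corollary 2.2).

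(b) Consider a nonsingular block Hankel matrix with $\ell\times\ell$ blocks of order $b$. Its inverse is a difference of two products of block triangular Toeplitz or Hankel matrices, and this representation can be computed at cost $O^*(\ell b^\omega)$ (their appendix). Applying it to $b$ vectors takes a constant number of polynomial matrix products, which have the same cost.

Let $P$ be a random $m'\times m$ one-level Toeplitz matrix. Apply Lemma 3.1 to the first $c$ rows of $B$ and the first $c$ columns of $P$, for each $c\le m$. It follows that all leading minors of $BP$ are nonzero with high probability. Set $B^+=P(BP)^{-1}$.

Pad $BP$ with an identity block to obtain $G$ of order $\ell b$, where $\ell=\lceil m/b\rceil$, and choose the indeterminates in $\Delta$ at random. By (a), with high probability,
$$G^{-1}=\Delta K_rH^{-1}K_l\Delta,\qquad H=K_l\tilde GK_r=\big(U^T\tilde G^{i+j+1}U\big)_{0\le i,j<\ell}.$$
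Forming the blocks of $H$ takes $O(\ell)$ products of $\tilde G$ with $b$ vectors. So does applying $K_l$ to $b$ vectors, and so does applying $K_r$ by Horner's rule. Each such product costs $O^*(\sigma+b^2)$, including the multiplications by $P$, $\Delta$, $U$ and $U^T$. Together with (b), this gives the stated cost. No random choice depends on the right-hand sides. ∎

**Proof of Lemma 3.3.** The values of $h_ig_i$ on a cell $Q$ depend only on $h_i$ and $g_i|_{Q^+}$. Both are supported in boxes with sides at most $3w_1,\dots,3w_d$. Translate these boxes to the origin and apply a Kronecker substitution. The task becomes a product of univariate polynomial matrices of degree $O(v)$ and sizes $O(\rho)\times O(\rho)$ and $O(\rho)\times a$.

Evaluation and interpolation at $O(v)$ points cost $O^*(v\rho(\rho+a))$, which is $O^*(\tau(a))$. There remain $O(v)$ products of a $\rho\times\rho$ matrix by a $\rho\times a$ matrix. With a block diagonal left factor, $\lfloor R^{d-1}/\rho\rfloor$ of them fit into one product of cost $\mathrm{MM}(R^{d-1},R^{d-1},a)$. The number of these larger products is $O(1+v\rho/R^{d-1})=O(NR^{-d})$. ∎

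The remaining proofs use exact fundamental solutions. Only their existence is needed.

**Lemma A.1.** *If $T$ is surjective, then for each $y\in C$ there is a $G_y\in\mathcal M$ that agrees with $\mathbf 1_y$ on $C$.*

*Proof.* If $y\in I$, choose $u\in\mathbb F^J$ with $Tu=\mathbf 1_y$. If $y$ is an input position outside $J$, choose $u'\in\mathbb F^J$ with $Tu'=(A\mathbf 1_y)|_I$, and let $u=\mathbf 1_y-u'$. In both cases, take $G_y=(u,Au)$. ∎

**Proof of Lemma 3.4.** Call $Q$ a *boundary cell* if $Q^+$ meets both $C$ and its complement. We first show that there are $O(\rho)$ such cells.

In a given sheet, the condition says that $Q^+$ meets both an order-convex set $\Omega\subseteq\mathcal B$ and its complement. Consider the cells $Q_k$ with indices on a line $z+ke$, where $k\in\mathbb Z$ and $e=(e_1,\dots,e_d)$. Let $k_-$ and $k_+$ be the smallest and largest $k$ for which $Q_k^+$ meets $\Omega$. If $k_-+3\le k\le k_+-3$, then each point of $Q_k^+$ lies componentwise between any point of $Q_{k_-}^+$ and any point of $Q_{k_+}^+$. Hence $Q_k^+\subseteq\Omega$, and the line contains at most six boundary cells.

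All boundary cells have indices in $\prod_i[-e_i,m_i-1+e_i]$. A line that meets this box enters it through a face $z_i=-1$ with $e_i=1$, and each such face has $O(\rho)$ points. This proves the count.

A cell $Q\subseteq\Lambda_t$ has a neighbor $Q'$ outside $D_t$. Since $Q\subseteq D$, we have $Q'\subseteq C$. If $Q'$ is outside $D$, it is a boundary cell. Otherwise, $Q'$ is an output cell with $z_1\ge t$, so $Q$ is an output cell in $I$ with $z_1\in\{t-1,t\}$. Each case leaves $O(\rho)$ possibilities for $Q$.

A cell $Q$ that meets $\Lambda$ has a neighbor $Q'$ outside $D$. The set $(Q')^+$ contains $Q$, so it meets $C$, but it is not contained in $C$. Thus $Q'$ is a boundary cell, and there are again $O(\rho)$ possibilities for $Q$.

For the second claim, let $Q_1,\dots,Q_{k_t}$ now denote the cells of $\Lambda_t$. As above, $Q_i$ has a neighbor $Q_i'\subseteq C\setminus D_t$. Choose $y_i\in Q_i'$ closest to $Q_i$ in every coordinate, so that $Q_i\subseteq y_i+W$. Take $g_i=G_{y_i}$. Since $D_t\subseteq C\setminus\{y_i\}$, we have $g_i\in S_t$.

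By (4), $x^wg_i$ agrees with $\mathbf 1_{y_i+w}$ on $D\supseteq\Lambda_t$ for every $w\in W$. The image of (5) therefore contains every unit vector of $\mathbb F^{\Lambda_t}$. ∎

**Proof of Proposition 3.5.** We claim that, before stage $t$, every remaining vector agrees with its target on $D_t$. This holds for $t=0$, because all vectors and all targets vanish on $D_0$.

Suppose that the claim holds for $t$, that $B_t$ is surjective, and that Lemma 3.2 succeeds. Then $g_i\in S_t$, so (4) shows that the update leaves $f$ unchanged on $D_t^\circ$. By the choice of $h$, the updated vector agrees with its target on $\Lambda_t$. As $D_{t+1}=D_t^\circ\cup\Lambda_t$, the claim holds for $t+1$.

It remains to show that $B_t$ is surjective with high probability. A successful stage $j$ acts on all vectors with target zero by the same linear map $\Pi_j:S_j\to S_{j+1}$. This map is the identity on $S_{j+1}\subseteq S_j$, so it is onto.

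Condition on the initial values of the groups $0,\dots,t-1$ and on the random choices in the stages before $t$, and assume that these stages succeeded. This fixes the surjection
$$\Pi_{t-1}\cdots\Pi_0:S_0\to S_t.$$
The initial values of group $t$ are independent of everything conditioned on. The entries of $B_t$ are linear forms in these values. By Lemma 3.4, some choice of the values makes $B_t$ surjective. Hence some minor of order $|\Lambda_t|$ is a nonzero polynomial in them, of degree $O(N)$. The Schwartz–Zippel lemma and a union bound over the stages complete the proof. ∎

**Proof of Proposition 3.6.** Assume that Algorithm 1 succeeded. By (6), $\Phi u$ vanishes on $D^\circ$ for every $u\in\mathbb F^{J'}$.

For $y\in\Lambda$, the vector $G_y=(u,Au)$ vanishes on $D^\circ$. Hence $u\in\mathbb F^{J'}$ and $\Phi u=G_y$, which gives $B_\partial u=\mathbf 1_y$. Thus $B_\partial$ is surjective, and Lemma 3.2 applies.

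The vector $f+\Phi u'\in\mathcal M$ agrees with $\varphi$ on $D^\circ$ by (6), and on $\Lambda$ by the choice of $u'$. It therefore agrees with $\varphi$ on $C$, so its input part solves $Tu=\varphi$. For fixed random choices, the output is linear in $\varphi$. ∎

### B Proofs of results in Section 4

**Proof of Theorem 4.1.** We first bound the cost of Algorithm 2 for surjective $T$. We repeatedly use $\tau(a)\ge Na/R$.

*Solves in Algorithm 1.* There are at most $R$ stages and $O(R\rho)=O(R^d)=O(b)$ carried vectors. Each $B_t$ has $O(N/R)$ rows and columns. By Lemmas 3.2 and 3.3 and the condition $b\le N/R$, the solves of one stage cost
$$O^*\Big(\frac{N}{Rb}\big(\tau(b)+b^\omega\big)\Big).$$
Summing over the stages gives the first two terms of (7).

*Updates in Algorithm 1.* Every updated vector lies in $S_0$, so its input part is supported on a fixed set of $O(R\rho)$ cells. Split these cells into $O(R)$ sets of at most $\rho$ cells. By Lemma 3.3, one stage updates all input parts at cost $O^*(R\tau(R^d))$. Recomputing the output parts $Au$ costs $O^*(NR^d)$, which is within the same bound, as is the initial sampling. Summing over the stages gives the third term of (7).

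*The boundary system.* The map $\varphi\mapsto(E\varphi)|_\Lambda$ is a sum of $O(R)$ maps of the form (5). Hence $B_\partial$ can be applied to $b$ vectors at cost $O^*(Nb+R\tau(b))=O^*(R\tau(b))$. It has $O(N/R)$ rows, so the cost in Lemma 3.2 is within the first two terms of (7). The two complete applications of $E$ cost $O^*(NR^d)$.

*Arbitrary rank.* Let $c^*=|I|-\operatorname{rank}T$. Replace $n_1$ by $pn_1$, which changes $N$ by a constant factor and ensures $|\mathcal B|\ge|I|$. Let $Z_c$ consist of the first $c$ points of $\mathcal B$ in lexicographic order. This set is order-convex. Add an input sheet with index set $Z_c$, and append to $A$ a column with random coefficients. The result is a matrix $T_c=[T,P_c]$ of the form (1).

Apply Lemma 3.1 to a matrix $K$ whose rows form a basis of the left kernel of $T$. With high probability, $KP_{c^*}$ is invertible. Then $P_{c^*}$ is injective and
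$$\mathbb F^I=\operatorname{im}T\oplus\operatorname{im}P_{c^*}.\tag{8}$$
In particular, $T_c$ is surjective if and only if $c\ge c^*$.

To test a value of $c$, run Algorithm 2 on $T_c$ with a random right-hand side. Reject if a step fails or the time bound is exceeded, and otherwise check the result by one multiplication. A surjective $T_c$ passes with high probability. Any other $T_c$ passes with probability at most $1/|\Sigma|$, since its image is a proper subspace. Binary search thus finds $c^*$, and hence the rank, in $O(\log N)$ runs.

Now compute $(u,u')=T_{c^*}^+\varphi$. By (8), the system $Tu=\varphi$ is solvable if and only if $u'=0$, and then $u$ is a solution.

Finally, consider the linear map $u_0\mapsto(u_0,0)-T_{c^*}^+Tu_0$. By (8), it takes values in $\ker T\times\{0\}$, and it sends each $u_0\in\ker T$ to $(u_0,0)$. If $\ker T\neq0$, a random $u_0$ therefore gives a nonzero kernel vector with high probability. ∎

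**Proof of Theorem 4.2.** Take $R=\lfloor N^r\rfloor$ and $b=\lfloor N^\beta\rfloor$, where $0<dr\le\beta\le1-r$. The three terms of (7) have exponents
$$\eta_1=2-r+\gamma\big((d-1)r,\beta\big),\qquad \eta_2=1+(\omega-1)\beta,$$
$$\eta_3=1+(d+1)r+\gamma\big((d-1)r,dr\big).$$

For the first statement, let $\beta=1/3$ and $r\le1/(3d)$. The bounds $\omega\le3$ and $\gamma(s,t)\le s$ give $\eta_2,\eta_3\le5/3$. By (2), $\eta_1\le2-r/2$ if $r$ is sufficiently small.

For the second statement, let $r=2\delta_d$ and $\beta=(d-1)^2\delta_d$. The conditions $dr\le\beta$ and $\beta\le1-r$ are equivalent to $2d\le(d-1)^2$ and $4\le(d-1)^2$. Both hold for $d\ge4$. Since $\tfrac54(d-1)^2\delta_d=1-\delta_d$, the bounds (3) give
$$\eta_1\le2-2\delta_d+\delta_d=2-\delta_d,\qquad \eta_2\le2-\delta_d,$$
$$\eta_3\le1+\Big(2(d+1)+\frac{(d-1)^2}{2d}\Big)\delta_d.$$
It remains to check that the last bracket is at most $\tfrac54(d-1)^2$. For $d=4$, this reads $89/8\le90/8$. For $d\ge5$, the bracket is at most $5d/2+2\le\tfrac54(d-1)^2$. Hence $\eta_3\le2-\delta_d$. ∎

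### C Proofs of results in Section 5

**Proof of Corollary 5.1.** Let $V=(a_k^\alpha)_{k,\alpha}$. Following Eberly and Kaltofen (1997), choose a random diagonal matrix $\Delta=\operatorname{diag}(\lambda_1,\dots,\lambda_m)$ and put $H=V^T\Delta V$. If $S$ indexes a column basis of $V$, the Cauchy–Binet formula gives
$$\det H_{S,S}=\sum_{|K|=|S|}(\det V_{K,S})^2\prod_{k\in K}\lambda_k.$$
This is a nonzero polynomial in the $\lambda_k$. With high probability, $H$ and $V$ therefore have the same rank, and hence the same kernel.

We have $H_{\alpha,\alpha'}=\mu_{\alpha+\alpha'}$, where $\mu_\alpha=\sum_k\lambda_ka_k^\alpha$. The reflection $\alpha_i'\mapsto n_i-1-\alpha_i'$ preserves order-convexity and brings $H$ into the form (1).

The moments are computed by baby steps and giant steps (compare Nüsken and Ziegler, 2004; De Sa et al., 2016). Let $s_i=\lceil\sqrt{2n_i}\,\rceil$, and write each exponent $\alpha_i<2n_i$ as $\kappa_i+s_i\nu_i$ with $0\le\kappa_i,\nu_i<s_i$. Define
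$$X_{k,\kappa}=\prod_ia_{k,i}^{\kappa_i},\qquad Y_{k,\nu}=\prod_ia_{k,i}^{s_i\nu_i}.$$
These matrices have $O(N)$ rows and $O(\sqrt N)$ columns. All required moments are entries of $X^T\Delta Y$, which costs $O^*(N^{(\omega+1)/2})=O^*(N^{13/8})$. Replacing $\lambda_k$ by $\lambda_k\varphi_k$ gives $V^T\Delta\varphi$. A product $Vf$ has the same cost: arrange $f$ as a matrix $F_{\kappa,\nu}$ and take the row-wise inner products of $XF$ and $Y$.

Now solve $Hf=V^T\Delta\varphi$ by Theorem 4.2. If $Vf_0=\varphi$ for some $f_0$, this system is solvable, and every solution satisfies $f-f_0\in\ker H=\ker V$. Thus an interpolant exists if and only if a solution $f$ is found and $Vf=\varphi$. The rank and the kernel vector carry over directly. Since $13/8<2-\delta_d$, the cost is as stated. ∎

**Proof of Corollary 5.2.** Discard any $f_i$ that is zero. Apply Theorem 4.2 with $p=1$, $A=(f_1,\dots,f_q)$ and $n_1=\dots=n_d=k+1$. Let $I$ consist of the exponents of total degree at most $k$, and let the $i$th sheet of $J$ consist of those of total degree at most $k-\deg f_i$. These sets are order-convex, and $N=(k+1)^d\le d!\,M$. The solutions of $Tu=g$ are the required representations, and the required dimension is the rank of $T$. ∎
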